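\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\opt}{{\hbox{\sc opt}}}
\newcommand{\alg}{{\hbox{\sc alg}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{A Poly-Loglog Randomized Online Algorithm\\ for Reordering Buffer Management on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that reordering buffer management on every tree metric has a
randomized online algorithm with competitive ratio
$O((\log\log k\Delta)^{13})$, where $k$ is the buffer size and $\Delta$ is
the aspect ratio of the tree. The algorithm uses no extra buffer space.
Ratios polynomial in $\log\log k$ were known only for stars, and the best
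ratio for general trees was logarithmic in $k$. For
$\Delta\le 2^{\mathrm{polylog}\,k}$, our bound matches the
$\Omega(\log\log k)$ lower bound of Adamaszek et al.\ up to the exponent.
The algorithm first computes a fractional solution, in the form of a
weighted family of deadlines for each item. It then builds one schedule for
each member of the family. Finally, it rounds these schedules to a single
schedule that never overflows the buffer.
\end{abstract}

\section{Introduction}

In reordering buffer management (RBM), items located at points of a metric
space arrive one by one and wait in a buffer with room for $k$ items.
Whenever the buffer is full, a server must travel to a waiting item and
remove it, and only then is the next item revealed. The goal is to minimize
the distance that the server travels. The problem was introduced
in~\cite{RSW02} for the uniform metric, where points are colors and the cost
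is the number of color changes. Weighted stars model color-dependent setup
costs~\cite{EW05}, and the line models the head of a disk~\cite{GS09}. All
of these are tree metrics, and the first algorithm for general metrics with
a polylogarithmic ratio also goes through trees~\cite{ERW10}.

On the uniform metric the randomized competitive ratio is
$\Theta(\log\log k)$. The lower bound is due to Adamaszek et
al.~\cite{ACER11} and the upper bound to Avigdor-Elgrabli and
Rabani~\cite{AR13}. For weighted stars, Avigdor-Elgrabli et
al.~\cite{AIMR15} obtained $O((\log\log k\gamma)^2)$, where $\gamma$ is the
ratio between the largest and the smallest weight. To our knowledge, all
published bounds beyond stars are at least logarithmic. For trees of
hop-diameter $D$, the ratio $O(D\log k)$ of~\cite{ERW10} was improved to
$O(\log D+\log k)$ by Englert and R\"acke~\cite{ER17}. For $N$ evenly spaced
points on a line the ratio is $O(\log N)$~\cite{GS09}. For $N$-point metrics
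of aspect ratio $\Delta$ it is
$O(\log\Delta+\min\{\log N,\log k\})$~\cite{KR17}. The analyses
in~\cite{ER17,KR17} remain valid against an optimum whose buffer is larger
by a constant factor. No analysis of this kind can give $o(\log k)$ on all
stars~\cite{Abo08}.

We prove that the doubly logarithmic behavior extends to all trees. On a
tree whose diameter is $\Delta$ times its shortest edge, the randomized
competitive ratio is $O((\log\log k\Delta)^{13})$. If $\Delta$ is at most
quasi-polynomial in $k$, this replaces $\log k$ by a polynomial in
$\log\log k$, whatever the depth and the size of the tree. No deterministic
algorithm has such a guarantee, even on the uniform metric~\cite{ACER11}.

The result is not a complete answer. The bound depends on $\Delta$, as the
bound of~\cite{AIMR15} does, and for very large $\Delta$ it is weaker than
that of~\cite{ER17}. The exponent is not claimed to be tight, and on stars
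the earlier bounds are better. Also, the algorithm is obtained through the
minimax theorem, so we make no claim about its running time.

We follow the plan of~\cite{AR13}, which is to compute a fractional solution
and round it online. From~\cite{ACER12,AR13} we also take the idea that an
inverse logarithmic fraction of the buffer can be sacrificed, and
from~\cite{AR13} the separate treatment of large and small blocks. In those
papers a color block is a unit with a fixed price. On a tree there are no
such units, and three new difficulties arise.

The first is that items share edges. An algorithm that waits for items to
pay for their own removal may serve one tour of the optimum in $\log k$
installments, and pay for the shared edges each time. We instead commit to
deadlines in advance. They come from values that approximate egalitarian
cost shares~\cite{DR89}, and committing to them resembles the forward
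simulation of~\cite{AT19}. Each item gets $O(\log\log k\Delta)$ deadlines
with exponentially increasing weights, as in randomized ski
rental~\cite{KMMO94}. Meeting the deadlines is a case of online service
with deadlines~\cite{AGGP17}. General bounds for such problems are too weak
here. For instance, with a fixed root the bounds of~\cite{BFNT17,ACKPZ26}
are linear in the depth. We use the fact that our deadlines split into a
few nested families, and lose only the square of the logarithm of the
nesting depth on each family.

The second difficulty is that the optimum may sit far from our server and
serve new items there for free. We work against a known input distribution,
and stay near the median of the conditional distribution of the optimum's
position. The optimum is then somewhere else with constant probability, and
in that event it must store those items. This cancels the loss. Designing
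online algorithms through minimax and the posterior of the optimum is the
method of Kesselheim et al.~\cite{KMPS26}, and it is also used for the
$k$-server problem in~\cite{OAI26}.

The third difficulty is that sampling a fractional solution respects the
buffer size only on average, and a single rare tour may account for most of
the average. We show that room in the buffer can be reserved
deterministically at the distance scales where many items are waiting. Once
this is done, either the reserve suffices or every tour has a small effect
and sampling is reliable.

Section~\ref{sec: prelim} sets up notation and derives the main theorem from
its three ingredients. Section~\ref{sec: frac} describes the fractional
algorithm, and Section~\ref{sec: analysis} analyzes it.
Section~\ref{sec: deadlines} shows how to meet the deadlines online, and
Section~\ref{sec: rounding} gives the rounding. We chose short proofs over a
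smaller exponent.

\section{Preliminaries}\label{sec: prelim}

Fix a finite tree and a starting vertex $b_0$. Scale the shortest edge to
$1$, round the lengths up to integers, and subdivide the edges. At the cost
of a factor of $2$ in the ratio and in $\Delta$, we may thus assume that all
edges have length $1$ and that the diameter is at most $\Delta$. The
distance is denoted by $d$, and the {\em size} $|T|$ of a subtree $T$ is its
number of edges. Deleting an edge leaves two components, which we call its
{\em sides}. Each side determines its edge.

We use the following form of RBM. In step $t$ an item arrives. Then the
server walks, and serves every pending item at a vertex that it visits. The
number of pending items, called the {\em load}, must be at most $k$ at the
end of every step. After the last step, a final walk serves the remaining
items. This is RBM with a buffer of size $k+1$, since an RBM algorithm can
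output the items lazily in the order in which the walk serves them. It is
convenient to allow steps in which no item arrives. Let $\opt$ be the
optimal cost, including the final walk. Let $\alg$ be the cost of an online
algorithm, excluding the final walk. The next lemma is standard, and its
proof is in the appendix.

\begin{lemma}\label{lm: minimax}
Suppose that for every $n$ and every distribution on inputs with $n$ steps,
there is a feasible online algorithm with $\E[\alg]\le\rho\,\E[\opt]$. Then
there is a randomized online algorithm whose expected total cost on every
input is at most $(2\rho+1)\opt$.
\end{lemma}

From now on we fix $n$, a distribution, and an optimal solution for each
input. We write $\Pr_t$ and $\E_t$ for probability and expectation
conditioned on the first $t$ steps of the input. At the end of step $t$ the
optimum is at vertex $o_t$, and its set of pending items is $O_t$. Thus
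$|O_t|\le k$.

Our server returns at the end of step $t$ to a vertex $b_t$, called the
{\em root}. To find $b_t$, start at $b_{t-1}$. As long as some incident edge
leads into a side $S$ with $\Pr_t[o_t\in S]>\frac23$, cross that edge. The
walk never turns back, so it ends. Let $M=\sum_t d(b_{t-1},b_t)$.

\begin{claim}\label{cl: root}
If a side $S$ does not contain $b_t$, then $\Pr_t[o_t\in S]\le\frac23$.
Moreover, $\E[M]\le 3\,\E[\opt]$.
\end{claim}

\begin{proof}
The first part follows from the stopping rule. Each crossing in step $t$
decreases the conditional expectation of the distance from the root to $o_t$
by more than $\frac13$. The distance between the root and the optimum is
initially $0$, and the moves of the optimum increase it by at most $\opt$ in
total.
\end{proof}

A {\em schedule} $Z$ is a sequence of subtrees $T_1,\dots,T_n$ with
$b_{t-1},b_t\in T_t$. In step $t$ it serves all its pending items that lie
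in $T_t$. Its size is $|Z|=\sum_t|T_t|\ge M$, and a server can execute it at
cost at most $2|Z|$. The stepwise union of schedules is a schedule. A
schedule need not respect the bound on the load.

Logarithms are to base $2$. We use the parameters
$$
\Lambda=\lceil\log(8k\Delta)\rceil,\qquad s=\frac{k}{4\Lambda},\qquad
J=\lceil\log(32\Lambda)\rceil,\qquad \pi_j=\frac{2^{j-1}}{2^J-1}
\quad(j=1,\dots,J).
$$
The weights $\pi_j$ sum to $1$. We have $\pi_J>\frac12$,
$2^{-J}<\pi_1\le 2^{1-J}$, $s\le k/12$, and $2^Js\ge 8k$.

\begin{theorem}\label{thm: main}
On every tree of aspect ratio $\Delta$, RBM has a randomized online
algorithm with competitive ratio $O((\log\log k\Delta)^{13})$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm: frac} and Lemma~\ref{lm: deadlines} give online schedules
$Z_1,\dots,Z_J$ with $\E[\sum_j\pi_j|Z_j|]=O(J^9)\,\E[\opt]$.
By~\eqref{eq: frac load}, the $\pi$-average of their loads is at most $k+2s$
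at the end of every step. Lemma~\ref{lm: rounding} turns them into an online
schedule with load at most $k$ and expected size $O(J^{13})\,\E[\opt]$. Now
apply Lemma~\ref{lm: minimax}.
\end{proof}

\section{The Online Fractional Solution}\label{sec: frac}

The algorithm of this section does not move the server. It maintains a
{\em pool} $V$ of items and an integer {\em clock} $c$, initially $0$. Put
$B=J+2$ and $h=2^J$. Every item $x$ in the pool has a {\em level}
$a\in\{0,\dots,h\}$, which never increases, and a {\em value}
$v(x)=B^a/(4k)$. A {\em level-$a$ block} is a set of clock values of the
form $[uB^a,(u+1)B^a)$, for an integer $u$.

Each time an item is lowered to a level $i$, it receives a {\em mark} of
level $i$. A mark of level $i$ that is made at clock value $c$ has the
{\em deadlines}
$$
D_j=\left(\lfloor c/B^i\rfloor+j+1\right)B^i,\qquad j=0,1,\dots,J.
$$
At any moment, $V_j$ is the set of items in the pool that have no mark whose
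deadline $D_j$ has been reached by the clock. An item leaves the pool when
the clock reaches the deadline $D_J$ of any of its marks, so
$V_0\subseteq V_1\subseteq\dots\subseteq V_J=V$. The reader may think of an
item outside $V_j$ as served to the extent $\pi_j$.

Step $t$ has three parts.

{\em Arrival:}\/ The new item, if there is one, enters the pool at level
$h$. The root moves to $b_t$, and all items located at $b_t$ leave the pool.

{\em Markings:}\/ The {\em $i$-excess} of a subtree $T\ni b_t$ is the total
value of the pool items in $T$ of level at most $i$, minus $|T|$. As long as
some $i$-excess is positive, take the least such $i$ and a subtree
$T\ni b_t$ of maximum $i$-excess. Lower every pool item of level $i$ in $T$
to level $i-1$, and mark it. We call one such iteration a {\em marking}. By
the choice of $i$, it lowers at least one item.

{\em Ticks:}\/ As long as $\sum_{j=1}^J\pi_j|V_j|>k+2s$, increase the clock
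by $1$. We call one such iteration a {\em tick}.

Thus, at the end of every step,
\begin{equation}\label{eq: frac load}
\sum_{j=1}^J\pi_j|V_j|\le k+2s .
\end{equation}

The markings and the ticks form one sequence of events. The {\em $j$-window}
of a mark is the interval of this sequence from the marking that made it to
the tick that brings the clock to $D_j$. The window is {\em closed} if this
tick occurs by the end of step $n$. The {\em steps of a window} are those
from the step of its first event to the step of its last event, inclusive. A
schedule {\em meets} the window if the marked item lies in $T_t$ for one of
these steps $t$. If a schedule meets all closed $j$-windows, then at the end
of every step all its pending items are in $V_j$.

\begin{theorem}\label{thm: frac}
For every input there are offline schedules $Z^*_1,\dots,Z^*_J$ such that
$Z_j^*$ meets all closed $j$-windows, and
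$\E\left[\sum_j\pi_j|Z_j^*|\right]=O(J^6)\,\E[\opt]$.
\end{theorem}

\section{Analyzing the Fractional Algorithm}\label{sec: analysis}

We begin with some basic properties. In particular, they show that every
step terminates.

\begin{observation}\label{obs: basic}
\begin{enumerate}
\item[(i)] The pool never has more than $4k$ items, and no level becomes
negative.
\item[(ii)] After the markings of step $t$, all levels are below $h$, and
the pool items in any subtree $T\ni b_t$ have total value at most $|T|$.
\item[(iii)] An item is in the pool at a given level $a<h$ during at most
$J+1$ level-$a$ blocks. From any such moment it leaves the pool within
$(J+1)B^a$ ticks.
\item[(iv)] Suppose a marking uses the subtree $T$ and gives $x$ a mark of
level $i$. Let $S$ be a side that contains $x$ but not the root. Let $T_S$
consist of the edge of $S$ and the part of $T$ inside $S$. Right after the
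marking, the pool items in $T\cap S$ of level at most $i$ have total value
at least $|T_S|/B$.
\end{enumerate}
\end{observation}

\begin{proof}
By~\eqref{eq: frac load} and $\pi_J>\frac12$, every step ends with
$|V|\le3k$. So $|V|\le 4k$ always, and the items of level $0$ have total
value at most $1$. No pool item is at the root, so the $0$-excess is never
positive. This gives (i). An item of level $h$ has value above $\Delta$, so
the path to it has positive $h$-excess. This and the stopping rule give
(ii). Part (iii) follows from the deadline $D_J$ of the item's mark of level
$a$. For (iv), deleting $T_S$ from $T$ does not increase the $(i+1)$-excess.
So before the marking, the items in $T\cap S$ of level at most $i+1$ had
total value at least $|T_S|$. The marking brings all of them to level at
most $i$, and divides each value by at most $B$.
\end{proof}

We call the items in (iv) the {\em witnesses} of the mark for the side $S$.

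\subsection{Bounding the holding time}

By (ii) and (iii), the items in a subtree $T$ that contains the root spend a
total of $O(kJ|T|)$ further ticks in the pool. We would like to apply this
to the walks of the optimum, but these need not contain the root. We
therefore replace them by subtrees that do. Everything in this subsection is
used only in the analysis.

An edge $e$ has an {\em alarm} in step $t$ if, under $\Pr_t$, the optimum
has traversed $e$ in the steps following the previous alarm of $e$ with
probability more than $\frac16$. (Step $0$ serves as the initial alarm and
is not counted.) The intervals between alarms are disjoint, so the expected
number of alarms on all edges is at most $6\,\E[\opt]$. We say that $e$ is
{\em touched} in step $t$ if it has an alarm, or is traversed by the root or
by the optimum in that step. By Claim~\ref{cl: root}, the expected number of
touches is at most $10\,\E[\opt]$.

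Partition the steps into {\em periods} $(t_0,t_1]$, beginning with $t_0=0$.
The {\em path} of a period joins $b_{t_0}$ to $o_{t_0}$. The period ends at
the first $t_1>t_0$ such that every edge of its path is touched in
$(t_0,t_1]$, or at $t_1=n$ if there is no such step. The {\em tree} of the
period is the union of its path with the walks of the root and of the
optimum in $(t_0,t_1]$. It contains $b_t$ for all $t\in[t_0,t_1]$. For such
$t$, let $n_t$ be the number of items that arrived in $(t_0,t]$ and are not
in $O_t$.

An item $x$ is {\em safe} in step $t$ if $\Pr_t[x\in O_t]\ge\frac16$. There
are at most $6k$ safe items in any step.

\begin{claim}\label{cl: safe}
If $t_0<t<t_1$, then all the items counted in $n_t$ are safe in step $t$.
\end{claim}

\begin{proof}
Some edge $e$ of the path is not touched in $(t_0,t]$. Let $S$ be its side
that contains $o_{t_0}$. Then $b_t\notin S$, and the optimum stays in $S$
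during these steps. So the items in question lie in $S$, and they arrived
after the last alarm of $e$. Now consider all inputs that agree with the
present one on the first $t$ steps. With probability at least $\frac13$ the
optimum ends step $t$ outside $S$, by Claim~\ref{cl: root}. With probability
at most $\frac16$ it has traversed $e$ since the last alarm. So with
probability at least $\frac16$ it has been outside $S$ ever since that
alarm, and then it still holds all these items.
\end{proof}

Each period makes several {\em sweeps} of its tree. It sweeps in step $t_0$
(if $t_0>0$) and in step $t_1$. It also sweeps in a step $t\in(t_0,t_1)$ if
$n_t>s+\frac76n_{t'}$, where $t'$ is the step of its previous sweep
(initially $t'=t_0$, and $n_{t_0}=0$). A sweep takes place after the
markings and before the ticks of its step. From then on, every item that has
arrived so far and lies in the tree is called {\em swept}.

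\begin{claim}\label{cl: sweeps}
The expected sum, over all sweeps, of the size of the swept tree is
$O(J)\,\E[\opt]$.
\end{claim}

\begin{proof}
By Claim~\ref{cl: safe}, $n_t\le6k$ for $t<t_1$. So a period makes
$O(\log(k/s))=O(J)$ sweeps. The paths of all periods but the last have total
length at most the number of touches. The last path has length at most
$M+\opt$. The remaining parts of the trees have total size at most $M+\opt$.
\end{proof}

In sums over ticks, all sets are taken just before the tick.

\begin{lemma}\label{lm: holding}
$\displaystyle
\E\Big[\sum_{\rm ticks}\Big(s+\sum_{j=1}^J\pi_j|V\setminus V_j|\Big)\Big]
=O(kJ^2)\,\E[\opt]$.
\end{lemma}

\begin{proof}
Consider a tick in a step $t$ of the period $(t_0,t_1]$. Let $C$ be the
number of swept items in $V$, and let $N$ be the number of safe items that
are not in $V$. We first show that
\begin{equation}\label{eq: late}
|V\setminus O_t|\le \tfrac76C+s+\tfrac16N .
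\end{equation}
Items that the optimum served in an earlier period were swept at the end of
that period. Items that arrived by step $t_0$ and that it serves in this
period were swept in step $t_0$. So every unswept item outside $O_t$ is
counted in $n_t$. If there is a sweep of this period in step $t$, there are
no such items and~\eqref{eq: late} holds. Otherwise $t<t_1$. Let $t'$ be the
step of the last sweep. The items counted in $n_{t'}$ are swept, so at most
$n_t-n_{t'}\le s+\frac16n_{t'}$ items outside $O_t$ are unswept. The items
counted in $n_{t'}$ are also safe in step $t$, by Claim~\ref{cl: safe}. Each
of them therefore contributes to $C$ or to $N$, so $n_{t'}\le C+N$. This
proves~\eqref{eq: late}.

Since the tick takes place,
$$
2s+\sum_j\pi_j|V\setminus V_j|<|V|-k\le|V\setminus O_t|-|O_t\setminus V| .
$$
The left-hand side and $N$ are determined by the first $t$ steps, and
$\E_t[|O_t\setminus V|]\ge\frac16N$. Applying $\E_t$ and
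using~\eqref{eq: late}, we get
$$
s+\sum_j\pi_j|V\setminus V_j|\le\tfrac76\,\E_t[C].
$$
The number of ticks in step $t$ is also determined by the first $t$ steps.
It remains to bound the expectation of $\sum_{\rm ticks}C$. By
Observation~\ref{obs: basic}(ii) and (iii), the items swept by one sweep of
a tree $T$ contribute at most $4k(J+1)|T|$ to this sum. The lemma follows
from Claim~\ref{cl: sweeps}.
\end{proof}

\subsection{Bounding the cost of the windows}

Fix an input and an index $j\in\{1,\dots,J\}$. For a side $S$, let $\W_S$ be
the set of closed $j$-windows whose item lies in $S$ and which have
$b_t\notin S$ for all their steps $t$. Let $\nu_S$ be the maximum number of
windows in $\W_S$ that are pairwise disjoint as intervals of events. The
next claim adapts the top-down construction of~\cite{BBB15} to a moving
root.

\begin{claim}\label{cl: offline}
Some schedule of size at most $M+2\sum_S\nu_S$ meets all closed $j$-windows.
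\end{claim}

\begin{proof}
For each side $S$ we define a set $A_S$ of steps that contains a step of
every window in $\W_S$. We treat the sides in order of decreasing
cardinality. Direct the edge of $S$ into $S$, and let $u$ be its tail. A
step is a {\em candidate} for $S$ if $u$ lies on the root's walk in that
step, or if the step belongs to $A_{S'}$ for a side $S'\supsetneq S$ whose
edge has head $u$.

Take a window in $\W_S$, and let $R$ be the subtree spanned by the roots
$b_t$ of its steps. Then $R$ is disjoint from $S$. If $u\in R$, one of the
steps of the window is a candidate of the first kind. Otherwise, the last
edge on the path from $R$ to $u$ enters a side $S'\supsetneq S$, and the
window belongs to $\W_{S'}$. So in both cases the window has a candidate
step. Let $A_S$ be an inclusion-minimal set of candidates that contains a
step of every window in $\W_S$. Each step of $A_S$ has a window that
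contains no other step of $A_S$. The windows of every second step are
pairwise disjoint, so $|A_S|\le2\nu_S$.

Let $T_t$ be the root's walk in step $t$ together with the edges of all
sides $S$ with $t\in A_S$. It is connected by the definition of a candidate.
Take any closed $j$-window, with $R$ as above. If its item lies in $R$, then
the root's walks meet the window. Otherwise, the last edge on the path from
$R$ to the item enters a side $S$ with the window in $\W_S$, and a step of
$A_S$ meets it.
\end{proof}

For an item $y$, let $H(y)$ be the number of ticks just before which
$y\in V_j\setminus V_{j-1}$. We now charge the windows to these ticks.

\begin{claim}\label{cl: witness}
Consider an inclusion-minimal window in $\W_S$. Let $y$ be a witness of its
mark for $S$, and let $a$ be the level of $y$ right after the marking. Then
$H(y)\ge B^a$.
\end{claim}

\begin{proof}
Let $D$ be the deadline at which the window ends. Let $\sigma$ be the least
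deadline $D_j$ among all marks that $y$ ever receives. The mark of level $a$
of $y$ was made no later than the mark of the window, and its level is no
higher. So $\sigma\le D$. If $\sigma$ were attained by a mark made after the
start of the window, the window of that mark would be a strictly smaller
member of $\W_S$. So $\sigma$ is attained by a mark made no later than the
start of the window, and this mark has a level $a'\ge a$.

For that mark, $D_{j-1}=\sigma-B^{a'}$. Consider the $B^{a'}$ ticks that
take the clock from $\sigma-B^{a'}$ to $\sigma$. Just before each of them,
$y$ has arrived, it is not in $V_{j-1}$, and none of its deadlines $D_j$ has
been reached. Nor has the root removed $y$ from the pool. Indeed, $y$ is in
the pool at the start of the window, and after that the root is outside $S$
until the clock reaches $D$.
\end{proof}

\begin{claim}\label{cl: packing}
$\sum_S\nu_S=O(J^4/k)\cdot\sum_yH(y)$.
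\end{claim}

\begin{proof}
For each side $S$ choose $\nu_S$ pairwise disjoint inclusion-minimal windows
in $\W_S$. We count the resulting pairs of a side and a window.

A {\em range} is a set of levels of the form $[u2^w,(u+1)2^w)$ with
$0\le w\le J$. Take a pair whose mark has level $i<2^J$. The set
$\{0,\dots,i\}$ is a disjoint union of at most $J$ ranges. By
Observation~\ref{obs: basic}(iv), for one of these ranges $R$ the witnesses
with levels in $R$ have total value at least $|T_S|/(BJ)$. Let
$p=\max R\le i$, and let $I$ be the level-$p$ block in which the mark was
made. Assign the pair to $(R,I)$.

Fix $(R,I)$. All windows assigned to it contain the tick that ends $I$. So
each side appears at most once, and none of these sides contains the root of
the step of that tick. Hence any two of these sides are nested or disjoint.
Repeatedly select an inclusion-maximal remaining side $S$, and discard all
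remaining sides whose edges belong to $T_S$, including $S$ itself. The
number of pairs assigned to $(R,I)$ is at most the sum of $|T_S|$ over the
selected sides.

The selected sides have disjoint sets of witnesses. This is clear for
disjoint sides. If $S'\subsetneq S$ is selected after $S$, then the edge of
$S'$ is not in the connected subtree $T_S$, so $T_S$ has no vertex in $S'$.
It follows that the number of pairs assigned to $(R,I)$ is at most
$$
BJ\sum_{(y,a)}\frac{B^a}{4k}.
$$
Here $(y,a)$ runs over all items $y$ and levels $a\in R$ such that $y$ is in
the pool at level $a$ at some moment of $I$, and $B^a\le H(y)$. The last
restriction is valid by Claim~\ref{cl: witness}.

A fixed $(y,a)$ appears for at most $J+1$ ranges $R$. For each of them it
appears for at most $J+1$ blocks $I$, by Observation~\ref{obs: basic}(iii).
Finally, the powers $B^a\le H(y)$ sum to at most $2H(y)$.
\end{proof}

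\begin{proof}[Proof of Theorem~\ref{thm: frac}]
By Claims~\ref{cl: offline} and~\ref{cl: packing}, we can take
$$
|Z_j^*|\le M+O(J^4/k)\cdot\sum_{\rm ticks}|V_j\setminus V_{j-1}| .
$$
For $j\ge2$ we have
$\pi_j|V_j\setminus V_{j-1}|\le2\pi_{j-1}|V\setminus V_{j-1}|$. For $j=1$ we
have $\pi_1|V_1\setminus V_0|\le2^{1-J}\cdot4k\le s$. Sum over $j$, and
apply Lemma~\ref{lm: holding} and Claim~\ref{cl: root}.
\end{proof}

\section{Meeting the Deadlines Online}\label{sec: deadlines}

Fix $j$. The schedule $Z_j^*$ is a function of the entire input, and we now
imitate it online.

\begin{lemma}\label{lm: deadlines}
There is an online schedule $Z_j$ that meets all closed $j$-windows and has
$\E[|Z_j|]=O(J^3)\,\E[|Z_j^*|]$.
\end{lemma}

We first split the marks into $J+1$ families. A mark of level $i$ belongs to
family $f\in\{0,\dots,J\}$ if its deadline $D_j$ lies in
$$
G_i=\{uB^i:\ u\equiv f\pmod{J+1}\}.
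$$
Fix a family. As $B\equiv1\pmod{J+1}$, we have
$G_0\supseteq G_1\supseteq\cdots$. As $j\le J$, the deadline of a mark of
level $i$ is the first point of $G_i$ that the clock reaches after the
marking. Let $g_t$ be the largest $i<h$ such that a tick of step $t$ brings
the clock to a point of $G_i$, and let $g_t=-1$ if there is none.

Regard each mark of the family as a {\em job}, located at its item and
released in the step of its marking. A schedule serves a job when its tree
contains the job, in the step of the release or later. It meets the closed
windows of the family if and only if, for every $t$, it has no pending job
of level at most $g_t$ at the end of step $t$.

For a side $S$, let $a_t(S)$ be the least level of a job released in $S$ in
step $t$. Let $\ell_t(S)$ be the least level of a job in $S$ that is pending
in $Z_j^*$ at the end of step $t$. Both are $h$ if there is no such job.
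Then $\ell_t(S)>g_t$ always.

The algorithm cannot see $\ell_t(S)$, and it uses the following estimate.
For $1\le i\le h$, let $\val(i)\in\{0,\dots,J\}$ be the exponent of the
largest power of $2$ that divides $i$. Put
$$
q_t(S)=\max\left\{i\in\{1,\dots,h\}:\
\Pr\nolimits_t[\ell_t(S)\ge i]\ge1-\frac{\val(i)}{J+1}\right\},
$$
and $q_t(S)=0$ if the set is empty. Then $q_t(S)>g_t$. Moreover, if
$q_t(S)=i\ge1$, then
\begin{equation}\label{eq: heavy interval}
\Pr\nolimits_t\left[i\le\ell_t(S)<i+2^{\val(i)}\right]\ge\frac1{J+1}.
\end{equation}
For $i=h$ this is the defining inequality. For $i<h$, the number
$i'=i+2^{\val(i)}\le h$ has $\val(i')>\val(i)$ and fails the defining
inequality, which gives~\eqref{eq: heavy interval} by subtraction.

Every side has a {\em label}, defined by $L_0(S)=h$ and
$$
L_t(S)=\max\big\{\min\{L_{t-1}(S),a_t(S)\},\ q_t(S)\big\}.
$$
Side $S$ is {\em raised} in step $t$ if $b_t\notin S$ and
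$q_t(S)>\min\{L_{t-1}(S),a_t(S)\}$. If $S'\subseteq S$, then each of $a_t$,
$\ell_t$, $q_t$, $L_t$ is at least as large on $S'$ as on $S$.

In step $t$, the algorithm puts a {\em token} on every edge of the root's
walk and on the edge of every raised side. An edge holds at most one token.
The algorithm takes $T_t$ to be the connected component of $b_t$ formed by
the edges with tokens. It then removes the tokens of $T_t$.

\begin{claim}\label{cl: tokens}
At the end of step $t$, the algorithm has no pending job of level at most
$g_t$.
\end{claim}

\begin{proof}
Consider a job of level $i$. We prove the following invariant for as long as
it is pending: if $S$ contains the job but not $b_t$, and $L_t(S)>i$, then
the edge of $S$ has a token.

First look at step $t$ just after the tokens are placed, and take such a
side $S$. If the root crossed its edge in this step, the edge has a token.
If the job was released in this step or $L_{t-1}(S)\le i$, then $S$ is
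raised. In the remaining case, the edge has a token by the invariant for
step $t-1$.

Next suppose that this token is removed, so the edge is in $T_t$. The
subsequent edges on the path to the job enter subsets of $S$. These have
labels above $i$, so their edges have tokens, and the job is served. Thus
the invariant holds at the end of the step.

If $i\le g_t$, all labels exceed $i$. Then the whole path from $b_t$ to the
job has tokens, and the job is served.
\end{proof}

\begin{claim}\label{cl: raises}
The expected number of raises is at most $(J+1)^2\,\E[|Z_j^*|]$.
\end{claim}

\begin{proof}
A raise of $S$ in step $t$ to $i=q_t(S)$ is {\em good} if
$i\le\ell_t(S)<i+2^{\val(i)}$. By~\eqref{eq: heavy interval}, it suffices to
show that on every input there are at most $(J+1)|Z_j^*|$ good raises.

Fix an edge $e$. Split the steps into runs, starting a new run in every step
in which the tree of $Z_j^*$ contains $e$. There may also be an initial run
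before the first such step. Within a run, all the roots $b_t$ are on one
side of $e$. Let $S$ be the other side. In a step in which its tree does not
contain $e$, the schedule $Z_j^*$ serves no job in $S$, so
$$
\ell_t(S)=\min\{\ell_{t-1}(S),a_t(S)\}.
$$
In the initial run, induction gives
$\min\{L_{t-1}(S),a_t(S)\}\ge\ell_t(S)$, so no raise is good.

In any other run, take good raises of $S$ in steps $t<t'$, to $i$ and $i'$
respectively. Then
$$
i'\le\ell_{t'}(S)\le\ell_t(S)<i+2^{\val(i)}.
$$
Every $u\in(t,t']$ has $a_u(S)\ge\ell_{t'}(S)\ge i'$. The label was $i$ in
step $t$, and it can drop only to these values $a_u(S)$. So a raise to $i'$
requires $i<i'$. Thus $i<i'<i+2^{\val(i)}$, which implies
$\val(i')<\val(i)$. Hence the run has at most $J+1$ good raises.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm: deadlines}]
Let $Z_j$ be the union of the schedules of the $J+1$ families. It meets the
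windows by Claim~\ref{cl: tokens}. The size of each of these schedules is at
most the number of tokens placed, which is at most $M$ plus the number of
raises. Apply Claim~\ref{cl: raises} and $M\le|Z_j^*|$.
\end{proof}

\section{Online Rounding}\label{sec: rounding}

The input distribution plays no further role. In this section the input is
fixed, and probabilities refer to the coins of the algorithm.

\begin{lemma}\label{lm: rounding}
Let $Z_1,\dots,Z_J$ be deterministic online schedules. Suppose that their
sets $P_1,\dots,P_J$ of pending items satisfy $\sum_j\pi_j|P_j|\le k+2s$ at
the end of every step. Put $\Phi=\sum_j\pi_j|Z_j|$. There is a randomized
online schedule whose load is at most $k$ at the end of every step, and
whose expected size is $O(J^4)(\Phi+\opt)$.
\end{lemma}

\subsection{The rounding algorithm}

In step $t$, for a set $X$ of items and a real $r\ge0$, let $f_X(r)$ be the
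largest number of items of $X$ in a subtree that contains $b_t$ and has size
at most $r$. All the sets $X$ that we use have at most $4k$ items, none of
them at $b_t$. Therefore
\begin{equation}\label{eq: scales}
f_X(1/2)=0\qquad\hbox{and}\qquad f_X(2^{\Lambda-1})=|X| .
\end{equation}
Suppose that the items of $X$ are pending in a schedule $W$ after its move
in step $t$, and that $f_X(2r)\ge f_X(r)+m$. To {\em buy $(X,r)$ against
$W$} is to add to our tree of step $t$ a smallest subtree that contains
$b_t$ and $f_X(2r)$ items of $X$. This purchase is {\em live} as long as the
trees of $W$ in the steps after $t$ have total size at most $r$.

\begin{observation}\label{obs: purchase}
While the purchase is live, $W$ has served at most $f_X(r)$ items of $X$. So
at least $m$ of the items that the purchase served are pending in $W$.
Moreover, consider any collection of purchases against
$W=(T_1,\dots,T_n)$, of which $N_t$ are live at the end of step $t$. Their
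total size is at most
$$
2\sum_{t=2}^nN_{t-1}|T_t|+N_n(\opt+M).
$$
\end{observation}

\begin{proof}
The trees of $W$ after step $t$ form a connected subtree that contains
$b_t$, which gives the first part. A purchase has size at most $2r$. If it
expires, then the trees of $W$ in the steps that begin with the purchase
live have total size more than $r$. If it never expires, we use instead that
it lies in the subtree spanned by all items and roots. That subtree has size
at most $\opt+M$.
\end{proof}

We build four schedules $Z,Z',Z'',\bar Z$. Each contains the previous one
and is computed without regard to the later ones. The output is $\bar Z$.

{\em The base.}\/ Call $j$ {\em heavy} if $\pi_j\ge1/(4J)$, and {\em light}
otherwise. Let $Z$ be the union of the schedules $Z_j$ with $j$ heavy, and
let $P$ be its set of pending items. Since $J$ is heavy, $|P|\le|P_J|\le3k$.

For every light $j$ and every step $u$, let $T_{j,u}$ be the tree of $Z_j$
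in step $u$. The {\em page} $(j,u)$ is the set of items that $Z_j$ serves in
step $u$. For a fixed $j$, the pages are disjoint.

{\em The reserve.}\/ Let $Y\subseteq P$ be the current set of pending items
of $Z'$. The {\em remainder} of a page is its intersection with $Y$. There
is one {\em class} for each $m\in\{s,2s,4s,\dots,2^Js\}$. A class is
{\em full} if it has $Q=48J(J+2)$ live purchases. In each step, $Z'$ first
takes the tree of $Z$. It then applies the following cases until neither
holds. Each application serves at least one item.

{\em Case 1:}\/ The remainder $X$ of some page $(j,u)$ has $|X|>s$ and
$f_X(\pi_j|T_{j,u}|)\ge|X|/2$. Add a subtree that contains $b_t$ and at
least half of $X$, and has size at most $\pi_j|T_{j,u}|$.

{\em Case 2:}\/ Class $m$ is not full, and $f_X(2r)\ge f_X(r)+m$ for some
$X\subseteq Y$ and $r>0$. Class $m$ buys $(X,r)$ against $Z$.

{\em The sample.}\/ In step $t$, the schedule $Z''$ takes the tree of $Z'$.
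For every light $j$ it also adds $T_{j,t}$ with probability $4J\pi_j$. All
these choices are independent.

{\em The repair.}\/ In step $t$, the schedule $\bar Z$ takes the tree of
$Z''$. Then, as long as its set $A$ of pending items has $|A|>k$, it finds
the least $r\in\{\frac12,1,2,4,\dots\}$ with
$f_A(2r)\ge f_A(r)+s/\Lambda$, and buys $(A,r)$ against $Z''$.
By~\eqref{eq: scales}, such an $r\le2^{\Lambda-2}$ exists, as otherwise
$|A|<s$. By the minimality of $r$,
\begin{equation}\label{eq: repair}
f_A(r)\le s .
\end{equation}
The load of $\bar Z$ is at most $k$ at the end of every step, by
construction.

\subsection{Performance guarantees}

\begin{claim}\label{cl: size}
$|Z'|=O(J^4)(\Phi+\opt)$ and $\E[|Z''|]\le|Z'|+4J\Phi$.
\end{claim}

\begin{proof}
We have $M\le|Z|\le4J\Phi$. Each application of Case~1 at least halves a
remainder whose cardinality is in $(s,3k]$. So there are at most $J$
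applications per page, and their total size is at most $J\Phi$. By
Observation~\ref{obs: purchase}, the purchases of each of the $J+1$ classes
have total size at most $Q(2|Z|+\opt+M)$. The bound on $Z''$ follows from
the sampling probabilities.
\end{proof}

Say that step $t$ {\em fails} if the load of $Z''$ at its end exceeds $k-s$.

\begin{claim}\label{cl: failure}
Every step fails with probability at most $e^{-3J}$.
\end{claim}

\begin{proof}
Take all sets at the end of the step. The sets $P$, $Y$ and $P_j$ do not
depend on the coins. We may assume that $|Y|>k-s$. Put $\delta=|P|-(k-s)$,
so $|P\setminus Y|<\delta\le 3k$. It suffices to show that the sampled pages
are likely to contain at least $\delta$ items of $Y$.

Different purchases serve different items of $Y$. So by
Observation~\ref{obs: purchase}, a full class $m$ has
$Qm\le|P\setminus Y|<\delta$. If a class $m$ is not full, then Case~2 does
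not hold for it, so
\begin{equation}\label{eq: flat}
f_X(2r)<f_X(r)+m\qquad\hbox{for all $X\subseteq Y$ and all $r>0$.}
\end{equation}
For $m=s$, \eqref{eq: scales} and~\eqref{eq: flat} would give
$|Y|\le s\Lambda=k/4<k-s$. So class $s$ is full, and $Qs<\delta$. Let $m$ be
the least class with $Qm\ge\delta$, which exists because $2^Js\ge8k$. Then
$m<2\delta/Q$, and~\eqref{eq: flat} holds for $m$.

Next we show that all remainders are small. Let $X$ be the remainder of a
page $(j,u)$, with $|X|>s$. Let $z$ be the distance from $b_t$ to $T_{j,u}$,
and put $r=\max\{\pi_j|T_{j,u}|,\ z/2\}$. As no item of $X$ is at $b_t$, we
have $r>0$. Case~1 does not hold, and $f_X(z/2)=0$, so $f_X(r)<|X|/2$. On
the other hand, $z+|T_{j,u}|\le3r/\pi_j\le2^{J+2}r$, so
$f_X(2^{J+2}r)=|X|$. Applying~\eqref{eq: flat} $J+2$ times gives
$|X|<2(J+2)m$. Remainders with $|X|\le s$ obey the same bound. So every
remainder has at most $4(J+2)\delta/Q$ items.

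Finally we bound the mean. For every $j$ we have
$|P\setminus P_j|\ge|P|-|P_j|$, and for heavy $j$ the set $P\setminus P_j$
is empty. Hence
$$
\sum_{j\ \rm light}\pi_j|P\setminus P_j|\ge|P|-(k+2s)=\delta-3s .
$$
The light weights sum to at most $\frac14$. Also $|P\setminus Y|<\delta$ and
$3s\le\delta/4$. Therefore
$\sum_{j\ \rm light}\pi_j|Y\setminus P_j|\ge\delta/2$, and some light $j$
has $4J\pi_j|Y\setminus P_j|\ge2\delta$.

The remainders of the pages of this $j$ partition $Y\setminus P_j$. So the
number of items in its sampled remainders is a sum of independent terms,
each between $0$ and $4(J+2)\delta/Q$, and its mean is at least $2\delta$.
By the Chernoff bound, it is below $\delta$ with probability at most
$e^{-Q/(16(J+2))}=e^{-3J}$. In the complementary event, the load of $Z''$ is
at most $|Y|-\delta\le k-s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm: rounding}]
It remains to bound the repair purchases. Let $N_t$ be the number of those
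that are live at the end of step $t$.

Suppose that $(A,r)$ is live. By Observation~\ref{obs: purchase}
and~\eqref{eq: repair}, at least $|A|-s>k-s$ items are pending in $Z''$. So
$N_t=0$ unless step $t$ fails. Each live purchase also accounts for at least
$s/\Lambda$ pending items of $Z''$, and these sets are disjoint. So
$N_t\le3k\Lambda/s=12\Lambda^2$. By Claim~\ref{cl: failure} and
$2^J\ge32\Lambda$,
$$
\E[N_t]\le12\Lambda^2e^{-3J}\le2^{-J-1}.
$$
The size of the tree of $Z''$ in a step is at most the sum of the sizes of
the trees of $Z',Z_1,\dots,Z_J$ in that step. These bounds do not depend on
the coins, and over all steps they sum to at most $|Z'|+2^J\Phi$. By
Observation~\ref{obs: purchase}, the expected total size of the repair
purchases is at most
$$
2^{-J-1}\left(2|Z'|+2^{J+1}\Phi+\opt+M\right)\le|Z'|+\Phi+\opt+M .
$$
Together with Claim~\ref{cl: size}, this gives
$\E[|\bar Z|]=O(J^4)(\Phi+\opt)$.
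\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lm: minimax}]
Only the set of visited vertices and the endpoint of a walk matter. So we
may assume that a deterministic algorithm has finitely many choices in each
step. For a fixed $n$ there are then finitely many inputs and finitely many
feasible deterministic algorithms. On a prefix of probability zero, an
algorithm can remain feasible by serving all pending items. By the
hypothesis and by averaging over the coins, every input distribution has a
deterministic response with $\E[\alg-\rho\,\opt]\le0$.

The minimax theorem now gives a distribution $\mu_n$ over feasible
deterministic algorithms with $\E[\alg]\le\rho\,\opt$ on every input with
$n$ steps. Padding with empty steps shows that the same holds on shorter
inputs. Extend these algorithms to longer inputs by serving all pending
items in every later step.

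The feasible deterministic algorithms for all finite inputs form a closed
subset of a countable product of finite sets. So a subsequence of $(\mu_n)$
converges weakly. The cost on a fixed input depends on finitely many
coordinates, so the limit satisfies $\E[\alg]\le\rho\,\opt$ on every input.
The final walk costs at most $\alg+\opt$, because the server can return to
$b_0$ and follow the optimal walk.
\end{proof}

\end{document}
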